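# A counterexample to the finite global curve attractor conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a hyperbolic postcritically finite rational map whose pullback relation on curves has infinitely many periodic curves and also has wandering curves. This disproves Pilgrim's finite global attractor conjecture. For the same map, it is undecidable whether a given curve is periodic, and tree lifting has no finite attractor.

## 1. Introduction

Let $f$ be a postcritically finite rational map with postcritical set $P$. A *curve* is an isotopy class of simple closed curves in $\hat{\mathbb C}\setminus P$ with at least two points of $P$ on each side. A *preimage* of a curve $\gamma$ is a curve represented by a component of $f^{-1}(\gamma)$. A curve is *periodic* if it is an iterated preimage of itself. It is *wandering* if it begins an infinite sequence of distinct curves, each a preimage of the previous one.

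Pilgrim conjectured that, apart from Lattès examples, every such $f$ has a *finite global attractor*: there are finitely many periodic curves and no wandering curves [P1, P2]. The main known cases are:

- polynomials, proved by Belk, Lanier, Margalit and Winarski by lifting trees [BLMW] (the hyperbolic case follows from [N, KPS], and exponential convergence is proved in [A1]);
- critically fixed maps, proved by Hlushchanka [H], and certain gluings of polynomials [A2];
- non-Lattès maps with $|P|=4$, proved by Bartholdi, Dudko and Pilgrim [BDP].

Kahn and Park [KP] recently obtained restrictions on a possible counterexample. We show that both halves of the conjecture fail.

**Theorem 1.** *There is a hyperbolic postcritically finite rational map $f$ with the following properties.*

1. *For every large $M$, at least $2^M$ curves are preimages of themselves under $f^{2M+1}$.*
2. *There is a wandering curve.*
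3. *No algorithm decides whether a curve, given as a word in $\pi_1(\hat{\mathbb C}\setminus P)$, is periodic.*

Conjecture D of [BDP] implies Pilgrim's conjecture, so it is false too. The finiteness theorems for trees in [BLMW] and [BDP] also do not extend to all rational maps. Here a *lift* of a tree $T\supset P$ is a subtree of $f^{-1}(T)$ that contains $P$ and has its leaves in $P$.

**Corollary 2.** *For this $f$, some sequence of successive lifts of a tree contains infinitely many isotopy classes.*

The degree of $f$ and the size of $P$ are very large. We do not settle the conjecture for small degree or for $|P|=5$.

**Idea of the proof.** As in the twisted rabbit problem [BN, BLMW], pulling back a twisted curve $T_K^z\gamma$ reads off a digit of $z$ and divides $z$ by a constant $D$. We make these digits act as a program operating on $\gamma$. The last command turns a number stored in $\gamma$ into a new exponent $z$. To reproduce itself, a program of length $M$ must therefore build a number of size $D^M$.

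The required speed comes from a Lattès cover of a four-holed subsurface, one of the kinds of piece singled out as a difficulty in [BDP]. This cover multiplies slopes by $p/q$, where $p/q$ is close to $1$ and $q$ is much larger than $D$. If $ap^n\equiv-1\pmod{q^n}$, then $n$ steps turn the integer slope $a$ into $a'-q^{-n}$, with $a'$ an integer. This creates a second twist of size about $q^n$, while the first shrinks only by $(p/q)^n$.

## 2. Covers and graphs

A *cover* $g:(S^2,P')\to(S^2,P)$ is an orientation-preserving branched cover such that $P$ contains $g(P')$ and the critical values. For free homotopy classes of loops, write $\gamma\xrightarrow{g}\gamma'$ if a positive power of $\gamma$ has a closed lift homotopic to $\gamma'$ in $S^2\setminus P'$. These relations compose. If $\gamma$ and $\gamma'$ are curves, the relation implies that $\gamma'$ is a preimage of $\gamma$, because a curve is not a proper power.

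We write $N(G)$ for a thin neighbourhood of a graph $G$. Dehn twists are left-handed. Thus $T_K^n$ inserts $K^n$ into a path when it crosses $K$ from left to right, and inserts $K^{-n}$ when it crosses from right to left.

### Graphs over a graph

Let $G\subset S^2$ be a finite connected graph. A *graph over $G$* is a finite connected graph $X\subset S^2$ with a graph map $X\to G$ that is injective on the half-edges at each vertex and preserves their cyclic order. Half-edges of $G$ with no lift at a given vertex are *missing* there. If none is missing, coning off the faces extends $X\to G$ to a branched cover.

**Lemma 3.** *Every graph $X$ over $G$ is contained in a graph over $G$ with no missing half-edges.*

*Proof.* Let $G^*$ be the dual graph. For each vertex of $X$, take a copy of the dual polygon of its image. Glue these polygons along the sides dual to edges of $X$. This gives a sphere with holes, mapped to $S^2$.

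Fix a spanning tree $T$ of $G^*$. To each boundary side lying over an edge $e^*\notin T$, glue a copy of the component of $S^2\setminus(T\cup e^*)$ on its free side. Every boundary circle now maps to a closed edge path in $T$. Such a path has two consecutive, mutually inverse edges. Glue them together, and repeat until the hole closes.

The result is a branched cover by a sphere containing $X$. Since $X$ is connected and has its original cyclic orders, we can identify this sphere with the original one, fixing $X$. Now take the preimage of $G$. ∎

We use four constructions. *Tiny* means contained in a small disc that avoids all marked points and all the cuts introduced below. Let $K$ be an embedded cycle of $G$, and call its left side the *inside*.

**Splicing.** Cut an edge of $X$ lying over a nonseparating edge $e$, and insert a tiny copy of $G$ cut open at $e$. This is the blowing-up operation of Pilgrim and Tan [PT]. In a covering graph it raises the degrees of the two adjacent faces by one.

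**Capping.** A path that enters the inside of $K$ and then leaves it determines a *pair* of consecutive crossings. On a strand of $X$ over this path, we *cap* the pair by adding a tiny circle that crosses the strand at these two points and covers $K$ once.

**Double cycles.** A *double cycle of degree $d$* along a simple closed curve is the boundary of a thin annulus around it. Both circles are oriented with the annulus on the left, and each covers $K$ with degree $d$. We say that each consists of $d$ *turns*. A strand traversing the annulus uses one pair of crossings. We attach different strands in different turns, each at the vertex over the appropriate point of $K$.

**Offsets.** Suppose a strand crosses a cycle over $K$. Detach it on the right side and reattach it $j$ turns further along. We say that it now crosses with *offset* $j$, and we regard those $j$ turns as part of the strand.

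On a cycle of degree $d$, the loop $K^{j+dk}$ lifts to $k$ circuits followed by $j$ turns. This gives the following rule.

> **Twisting rule.** Suppose a closed lift $\gamma'$ of a power of $\gamma$ crosses disjoint cycles $\tilde K_i$ of degree $d$, always with offset $j$, and all its other crossings over $K$ are capped. Then the same power of $T_K^{j+dk}\gamma$ has a closed lift homotopic to $\prod_iT_{\tilde K_i}^k\gamma'$.

### Clocks and a norm

Fix a connected graph $Z\subset S^2$ whose valences are all even. It is specified in §4.

A *clock of capacity $c\ge1$* is a simple closed curve $K$ that avoids the vertices of $Z$ and crosses each edge transversally, an even number of times and at least $2c$ times. For example, take the boundary of a thin neighbourhood of an arc crossing every edge at least $c$ times. We orient $K$ so that the vertices of $Z$ are outside.

The *marked set* $P$ of a clock has one point in each face of $G=Z\cup K$. The graph $G$ is a spine of $S^2\setminus P$ and has no separating edge. Give its edges length one, and let $\ell(\gamma)$ be the least length of a loop in $G$ homotopic to $\gamma$.

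Let $K',P',G',\ell'$ belong to a second clock. For a cover $g:(S^2,P')\to(S^2,P)$, let $\|g\|$ be the least constant such that every simple closed curve $\gamma$ satisfies
$$\sum_{\gamma'\subset g^{-1}(\gamma)}\frac{\ell'(\gamma')^2}{\deg(\gamma'\to\gamma)}\le\|g\|\,\ell(\gamma)^2 .$$
This norm is submultiplicative. The next estimate is in the spirit of D. Thurston's elastic graph criterion [T].

**Lemma 4.** *If a piecewise linear map $\phi:g^{-1}(G)\to G'$ is homotopic in $S^2\setminus P'$ to the inclusion, then $\|g\|\le\sum_e|\phi(e)|^2$. Here the sum is over edges, and $|\phi(e)|$ is path length.*

*Proof.* Represent $\gamma$ by a shortest loop in $G$. A lift $\gamma'$ of degree $d$ has $d\ell(\gamma)$ edges, counted with multiplicity. By Cauchy–Schwarz,
$$\ell'(\gamma')^2/d\le\ell(\gamma)\sum_{e\in\gamma'}|\phi(e)|^2.$$
All the lifts together traverse each edge at most $\ell(\gamma)$ times. ∎

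## 3. Selecting an instruction by a twist

An *instruction* is a graph $X$ over $Z$ that lies in the interior of a compact connected surface $\Sigma\subset S^2$ and contains a loop noncontractible in $\Sigma$. We call $\Sigma$ its *target*. For a loop $\gamma$ in $Z$, write $\gamma\xrightarrow{X}\gamma'$ if a positive power of $\gamma$ lifts to a loop in $X$ that is homotopic to $\gamma'$ in $\Sigma$.

A *cut system* is a finite set of disjoint proper arcs cutting $\Sigma$ into discs. Equivalently, the arcs connect all the boundary components.

An instruction has *type $(n,L,c)$* if, after an isotopy of $X$, we can choose $n$ parallel copies of each arc, called *cuts*, with these properties:

- the cuts are disjoint, avoid the vertices, and are transverse to $X$;
- each cut meets $X$ at most $L$ times;
- each edge of $X$ meets the union of the cuts at most $c$ times.

Type $(1,L,c)$ implies type $(n,L,nc)$.

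**Lemma 5.** *Let $K'$ be a clock with marked set $P'$. Let $\Sigma_1,\dots,\Sigma_t\subset S^2\setminus P'$ be surfaces with cut systems, possibly overlapping. There are a power of two $B>8t$ and a constant $C$, depending only on these data, with the following property.*

*Let $K$ be a clock of capacity $c$ with marked set $P$. Let $X_s\subset\Sigma_s$ be instructions of type $(Bm,L,c)$, where $m$ and $L$ are positive integers. Then there is a cover $g:(S^2,P')\to(S^2,P)$ such that:*

*(a) if $\gamma\xrightarrow{X_s}\gamma'$, then $T_K^{L(Bk+4s)}\gamma\xrightarrow{g}T_{K'}^{2mk}\gamma'$ for all $k\in\mathbb Z$;*

*(b) $\|g\|\le Cm/L$;*

*(c) every point of $P'$ is critical, and every point of $P$ is a critical value.*

*Proof.* **Step 1: a fixed picture.** Let $G_s$ be the spine of $\Sigma_s$ dual to its cut system. Isotope the spines in $S^2\setminus P'$ so that they meet only in transverse double points. By finger moves, make $K'$ cross every edge of every spine and pass through every double point, while staying transverse and avoiding vertices.

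At a double point of $G_s$ and $G_{s'}$ with $s>s'$, the curve $K'$ can pass through either pair of opposite quadrants. Choose the pair for which, in the direction of $K'$, the arm of $G_s$ comes first on the left side. It then comes second on the right side.

Put $H=K'\cup\bigcup G_s$ and $\nu=|K'\cap\bigcup G_s|$. Choose a power of two $B\ge2\nu(4t+4)$.

**Step 2: a graph $X$ over $G=Z\cup K$.** Draw $m$ parallel double cycles over $K$, each of degree $BL$, close to $K'$. Call their $2m$ circles *layers*, and take the first layer to be $K'$ itself.

Shrink each $\Sigma_s$ to a thin neighbourhood of $G_s$. An edge of $G_s$ traverses the annuli at most $\nu m\le Bm$ times. We can therefore position $X_s$ so that each traversal takes place in a thin rectangle around its own cut. In this rectangle, $X_s$ consists of at most $L$ parallel strands. We also arrange that the squares where two surfaces overlap lie in these rectangles.

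Each edge of $X_s$ now traverses the annuli at most $c$ times. Subdivide it at the points over $K$. Use one pair of crossings for each traversal, in order, and cap the other pairs.

It remains to attach the strands to the layers. A layer has at most $2\nu$ *sites*, at each of which it crosses one or two bundles of strands. Allot $(4t+4)L$ turns to each site, drawn in a small disc, and measure position within a site in units of $L$ turns.

- At a site with one bundle, from $X_s$, attach the strands in $[0,1]$ on the left and in $[4s,4s+1]$ on the right.
- At a site with two bundles, with indices $s>s'$, attach the bundle of $X_s$ in the same way. Attach the bundle of $X_{s'}$ in $[2,3]$ on the left and in $[4s'+2,4s'+3]$ on the right.

In each case the strands of $X_s$ receive offset $4sL$. At a double site the two bundles occur in opposite orders on the two sides, exactly as their arms do in Step 1. So the attachments can be drawn without crossings, and they replace the overlap square.

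We obtain an embedded graph $X$ whose map to $G$ preserves cyclic orders. It is connected: a noncontractible loop in $X_s$ crosses every cut parallel to some arc, and so meets every layer. By the twisting rule, (a) holds for any cover extending $X\to G$.

**Step 3: the estimate on $X$.** Call the attaching intervals *ports*, and the arcs of the layers between them *gaps*. There are at most $8\nu m$ gaps, each containing at least $L$ turns. Call the components left after deleting the open gaps *pieces*.

The strands at a port all come from one side of one cut. So each piece consists of ports together with a part of a single $X_s$, and this part lies in one component of $\Sigma_s$ cut along the layers.

Retract the picture onto $H$. On each piece, the retraction is constant or factors through a component of $G_s$ cut at $K'$. These components are trees, since $K'$ crosses every edge, and they belong to the fixed picture. Contract each piece within its tree, and compose with a fixed map $H\to G'$ homotopic to the inclusion.

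This gives a map $\phi:X\to G'$, homotopic to the inclusion, that is constant on pieces. It sends each gap to a path whose length is bounded by a constant $C_*\ge1$ depending only on the fixed picture. Parametrize these paths at constant speed. Then
$$\sum_{e\subset X}|\phi(e)|^2\le8\nu C_*^2\,m/L. \tag{1}$$

Every face of $X$ containing a point of $P'$ is bordered by a gap. Otherwise its boundary would lie in a piece and be null-homotopic, so the face would contain all of $P'$. This is impossible because the layers separate $P'$. Gaps have missing half-edges on both sides, so every such face has a missing half-edge.

**Step 4: completion.** Complete $X$ by Lemma 3, and call the edges outside $X$ *new*. Splice copies of $G$ into the new edges until two conditions hold: new edges lie over all edges of $G$, and each face of $X$ that meets $P'$ is divided into at least $|P'|$ faces. Move the new edges within the faces of $X$ so that the points of $P'$ lie in distinct faces. Each of these faces is bordered by a new edge. Extend $\phi$ over the new edges, keeping it homotopic to the inclusion.

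Now splice $n$ further copies of $G$ into every new edge $e$. Let $\phi$ collapse each copy, and divide the path $\phi(e)$ equally among the $n+1$ connecting edges. The contribution of $e$ to the sum of squares becomes $|\phi(e)|^2/(n+1)$. For large $n$, the total contribution of the new edges is at most $m/L$.

Cone off the faces, using the points of $P'$ and $P$ as cone points. Lemma 4 and (1) give (b). After the last splicing, every face that bordered a new edge has degree at least two, which gives (c). ∎

## 4. The commands

### The graph $Z$

The *pillow* is the quotient of $\mathbb R^2$ by the maps $z\mapsto\pm z+2\omega$, where $\omega\in\mathbb Z^2$. Its four corners are the images of $\mathbb Z^2$. Let $\alpha$ be the image of the line $y=\frac12$, oriented by increasing $x$. Let $\beta$ be the image of the line $x=\frac12$.

The graph $Y=\alpha\cup\beta$, with an extra vertex $o=(0,\frac12)$, is a spine of the complement of the corners. The circle $\alpha$ divides $\beta$ into a bottom edge and a top edge. Let $F_0$ and $F_1$ be small circles around the respective midpoints of these edges. Put
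$$Y^+=Y\cup F_0\cup F_1,\qquad T_F=T_{F_0}T_{F_1}.$$
The face containing $(0,0)$ is the *outer face*. By $T_\alpha$ we mean the twist about a parallel copy of $\alpha$ just above it. Thus $T_\alpha$, $T_\beta$ and $T_F$ all fix $o$.

For $r\in\mathbb Q$, define $w[r]\in\pi_1(Y,o)$ as follows. Go straight from $o$ to $(-\epsilon,0)$, where $\epsilon>0$ is small. Go once around the closed geodesic in direction $(-2r,1)$, and return to $o$. The twists $T_\alpha$ and $T_\beta$ are represented by the shears $(x-2y,y)$ and $(x,y+2x)$. Hence, for integers $a$ and $b$ with $b>0$,
$$T_\alpha^aw[r]=w[r+a],\qquad T_\beta^b\alpha=w\big[-\tfrac1{4b}\big]. \tag{2}$$

Let $Z=Y_1^+\vee Y_2\vee Y_3$ be the wedge at $o$ of one copy of $Y^+$ and two copies of $Y$, each drawn in the outer face of the others. Order them so that
$$\gamma_0=\alpha_1\alpha_2\alpha_3$$
bounds the outer face of $\alpha_1\vee\alpha_2\vee\alpha_3$. In particular, $\gamma_0$ is homotopic to a simple closed curve. Fix a clock $K_1$ of capacity one, with marked set $P_1$.

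### States and commands

Let $q$ be a large power of $4$, and put $p=q-3$. Then $p$ is odd and $p\equiv q\equiv1\pmod 3$. Let $h$ be a power of two, chosen below independently of $q$. For $w\in\pi_1(Y_1^+,o)$ and $v\in\mathbb Z^3$, define loops in $Z$ by
$$W(w;v_2,v_3)=w\cdot T_{\beta_2}^{hqv_2}\alpha_2\cdot T_{\beta_3}^{hqv_3}\alpha_3,\qquad R(v)=W(T_\beta^{hqv_1}\alpha;v_2,v_3).$$
Thus $R(0)=\gamma_0$. We use the following commands. The last three change only $w$ and preserve $v_2$ and $v_3$.

| Command | Effect |
|---|---|
| lin$(\mu)$ | $R(v)\mapsto R(\mu v)$, if $\mu v\in\mathbb Z^3$ |
| add$(e)$ | $R(v)\mapsto R(v+e)$ |
| third | $R(v)\mapsto R(v_1/3,v_2,v_3)$, if $3$ divides $v_1$ |
| launch | $R(v)\mapsto W(T_F^{2v_3}w[2v_1-\frac14];v_2,v_3)$ |
| exit | $R(v)\mapsto T_{K_1}^{2v_3}\gamma_0$ |
| gain | $T_F^{2q+8qk}w[r]\mapsto T_F^kw[pr/q]$ |
| gain′ | $T_F^{2q+8qk}w[r]\mapsto w[pr/q+k]$ |
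| burn$(d)$ | $T_\alpha^{(d-1)/3+dk}T_\beta^b\alpha\mapsto T_\alpha^kT_\beta^{qb/16}\alpha$ |

Here $\mu$ is a $3\times3$ matrix with entries in $\frac1q\mathbb Z\cap[0,2]$. Also $e\in\{-1,0,1\}^3$, $d\in\{p,q\}$, $k,b\in\mathbb Z$ and $r\in\mathbb Q$.

**Proposition 6.** *There are powers of two $h,L_1$ and integers $C_0,c_0$ such that, for all large $q$, each command is carried out by two successive instructions:*

- *a first half of type $(q/16,L_1,1)$, with target in $N(Z)$;*
- *a second half of type $(1,C_0q,c_0)$, with target in $N(Z\cup K_1)$.*

*Up to isotopy, the targets and their cut systems do not depend on $q$ or $\mu$.*

The rest of this section proves the proposition. *Bounded* means bounded independently of $q$ and $\mu$.

### Linear instructions

Let $\gamma'$ be a simple closed curve in a target. Let $\eta_j$ be disjoint simple closed curves, each crossing $\gamma'$. Choose integers $c_{ij}\ge0$, and degrees $d_1,d_2,d_3$ that are at least as large as every $|\eta_j\cap\gamma'|$.

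Draw a cycle along $\gamma'$ that covers the edge path $\gamma_0$ with very large degree. Along $\eta_j$, draw $c_{ij}$ double cycles over $\beta_i$, each of degree $d_i$. Every turn of $\gamma_0$ contains one pair of crossings with each $\beta_i$. Use a fresh turn for each annulus traversed, and cap all unused pairs. By the twisting rule, this instruction acts by
$$\prod_iT_{\beta_i}^{d_ix_i}\gamma_0\longmapsto\prod_jT_{\eta_j}^{2\sum_ic_{ij}x_i}\gamma'\qquad(x_i\in\mathbb Z). \tag{3}$$

For the first halves of lin, add, third, launch and exit, take $\eta_j=\beta_j$, let $(c_{ij})$ be the identity matrix, and take $d_i=2q$ and $\gamma'=\gamma_0$. There are two exceptions: for add, take $\gamma'=\prod T_{\beta_i}^{he_i}\gamma_0$, and for third, take $d_1=6q$. The exponent $hqv_i$ becomes $hv_i$, or $h(v_i+e_i)$, or $hv_1/3$, as appropriate.

Use the target $N(Y_1\vee Y_2\vee Y_3)$ and the cut system dual to its edges. Each cut meets the graph a bounded number of times. With $q/16$ copies of each arc, a circle of a double cycle meets $q/8$ cuts and has at least $2q$ turns. The cycle along $\gamma'$ has as many turns as we like. So we can place the vertices so that each edge meets at most one cut.

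For the second halves take $d_i=h$ and the following data. Coefficients not mentioned are zero.

- For lin$(\mu)$, take $\gamma'=\gamma_0$, $\eta_j=\beta_j$ and $c_{ij}=hq\mu_{ji}/2$. For add and third, do the same with $\mu=I$.
- For launch, take $\gamma'=T_{\beta_1}\gamma_0$. Use one double cycle over $\beta_1$ along the upper copy of $\alpha_1$, and one over $\beta_3$ along each of $F_0$ and $F_1$. For $i=2,3$, use $hq/2$ double cycles over $\beta_i$ along $\beta_i$.
- For exit, take $\gamma'=\gamma_0$ and one double cycle over $\beta_3$ along $K_1$.

Choose the power of two $h\ge2$ to exceed all the crossing numbers $|\eta_j\cap\gamma'|$ in this list. Equations (2) and (3) give the stated effects. Each graph consists of tiny circles and $O(q)$ circles parallel to fixed curves. So it has type $(1,O(q),O(1))$ for a fixed cut system of $N(Z\cup K_1)$.

### Wedges of instructions

We build the remaining commands one factor at a time. A *based instruction* over $Y$ or $Y^+$ is drawn in $N(Y)$ or $N(Y^+)$. It has a base vertex over $o$, located at $o$, at which the outer face lies to the right of the lift of $\alpha$. Write $w\Rightarrow w'$ if the least positive power of $w$ that has a closed lift at this vertex lifts to $w'$.

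Given three based instructions, wedge them at their base vertices. At every other vertex over $o$, attach tiny copies of the other two factors of $Z$, in the cyclic order of $Z$.

If $w_i\Rightarrow w_i'$ for each $i$, this instruction sends $w_1w_2w_3$ to $w_1'w_2'w_3'$. Indeed, the lift first follows the successive lifts of $w_1$, with tiny excursions reading $w_2w_3$, until it closes up at the base vertex. It then does the same in the second and third factors.

Cut systems for the three factors, kept away from the wedge point, combine to a cut system for the wedge. So types can be checked one factor at a time.

On the second and third factors we use the one-factor version of (3), namely $T_\beta^{dx}\alpha\Rightarrow T_\beta^{2cx}\alpha$. Take $(d,c)=(2q,1)$ in the first half and $(d,c)=(h,hq/2)$ in the second. These instructions have the required types, and together they preserve $v_2$ and $v_3$. It remains to treat the first factor.

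### The commands gain and gain′

**First half.** The preimage of $Y$ under the pillow map $(x,y)\mapsto(qx,y)$ consists of $\alpha$ and $q$ parallel copies of $\beta$. Lifting straight lines shows that this graph acts by $w[r]\Rightarrow w[r/q]$.

Draw it in $N(Y)$. Along each $F_i$, add a cycle covering $F_i$ with degree $8q$. This cycle crosses two bundles of $q$ strands. Attach them on the inner side in the turns $[0,q]$ and $[4q,5q]$, and give them offset $2q$. These account for all crossings over $F_i$, so
$$T_F^{2q+8qk}w[r]\Rightarrow T_F^kw[r/q].$$

Each added cycle has four attaching intervals, alternately on its inner and outer side, separated by gaps of $q$ turns. The faces on both sides of a gap contain holes of $N(Y^+)$. So each gap is crossed by $q$ parallel cuts, each meeting the graph once. These cuts join both holes inside $F_i$ to both adjacent corners.

There is one more family. Between any two consecutive copies of $\beta$ on the front of the pillow, a cut runs from a hole inside $F_0$ to a hole inside $F_1$. It meets three edges, lying over $F_0$, $\alpha$ and $F_1$.

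These nine families connect all eight holes. Their isotopy classes do not depend on $q$, and no edge is cut twice. So the instruction has type $(q/16,3,1)$.

**Second half.** The preimage of $Y$ under $(x,y)\mapsto(x,py)$ consists of $\beta$ and $p$ parallel copies of $\alpha$. Base it on the lowest copy. Since $p$ is odd, its topmost and bottommost edges cover the top and bottom edges of $\beta$. Add cycles of degree one along $F_1$ and $F_0$, and cap all other crossings over these two circles. Then
$$T_F^kw[r]\Rightarrow T_F^kw[pr].$$
The type is $(1,O(q),O(1))$. This completes gain.

For gain′ we use the same graph with a different target. Fill in the two top corner holes and the two holes inside $F_0$. Let the holes inside $F_1$ serve as the top corners. The resulting surface is identified with $N(Y)$, fixing $Y$. In it, $F_0$ is contractible and $F_1$ is isotopic to the upper copy of $\alpha$. So $T_F$ becomes $T_\alpha$, and (2) gives the stated effect.

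### The command burn

Put $u=q/16$ and $j=(d-1)/3$. Start with the preimage of $Y$ under $(x,y)\mapsto(ux,y)$. Splice $d-u$ copies of $Y$ into the lift of $\alpha$. Divide them as equally as possible between one edge at the left end of the pillow and one at the right end.

In the resulting covering graph, $\alpha$ has a single lift, of degree $d$. All lifts of $\beta$ have degree one. Of these, $u$ are parallel to $\beta$ and the rest are tiny. Hence
$$T_\alpha^{dk}T_\beta^b\alpha\Rightarrow T_\alpha^kT_\beta^{ub}\alpha .$$

Now slide the ends of all top edges back by $j$ turns along the lift of $\alpha$. The twist $T_\alpha^j$ inserts $\alpha^j$ after each descent from the top edge and $\alpha^{-j}$ before each ascent. This exactly compensates for the slide. So the new graph acts by
$$T_\alpha^{j+dk}T_\beta^b\alpha\Rightarrow T_\alpha^kT_\beta^{ub}\alpha .$$

The $u$ parallel circles are now attached in four intervals, alternately below and above. Each interval has length at most $u/2+O(1)$ turns. Up to a rotation and bounded error, they sit at positions $0$, $d/6$, $d/2$ and $2d/3$. For large $q$, the four gaps between them have more than $q/8$ turns each.

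In each turn of a gap, a cut from a top corner to a bottom corner crosses an edge next to the vertex over $o$ and meets nothing else. These four families connect all four corners, and their isotopy classes do not depend on $q$. So this first half has type $(q/16,1,1)$. The second half is the identity instruction $Y\to Y$.

This proves Proposition 6. ∎

## 5. The rational map

The *basic commands* are add, third, launch, gain, gain′, burn, and those lin$(\mu)$ whose entries lie in $\{0,\frac1q,\frac12,1,2\}$. Their number does not depend on $q$. Number them $1,\dots,t_0-1$, and give exit the number $t_0$.

We reserve the numbers $t_0+1,\dots,t$ for further commands lin$(\mu)$. The number $t$ is an absolute constant, fixed in §7. By Proposition 6, we may choose the matrices of these commands after all the constants below.

The order of the following choices matters.

1. Apply Lemma 5 to the clock $K'=K_1$ and the $t$ targets of the second halves. This gives $B_2$ and $C_2$.
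2. Choose a clock $K_2$ of capacity $B_2c_0$, with marked set $P_2$. Apply Lemma 5 to $K'=K_2$ and the targets of the first halves. This gives $B_1$ and $C_1$.
3. Choose a power of two $E>\max(8B_1C_0,\,C_1C_2)$, and put
$$D=\tfrac12L_1B_1EB_2,\qquad\delta=2L_1(B_1E+1),\qquad\rho=50\log_2D.$$
Then $D$ is a power of two, and $\delta t<D$ because $B_2>8t$.
4. Choose a large power $q$ of $4$, divisible by $D^6$ and $16B_1$, such that $\lambda:=\log_2q\ge\rho(\rho+2)$.

Put $m=q/(16B_1)$ and $L_2=2mE$, so that $L_2\ge C_0q$. The first halves have type $(B_1m,L_1,1)$, and the second halves have type $(B_2,L_2,B_2c_0)$. Lemma 5 therefore gives covers
$$g_1:(S^2,P_2)\to(S^2,P_1),\qquad g_2:(S^2,P_1)\to(S^2,P_2).$$

Let $f=g_1\circ g_2$. By Lemma 5(c), its postcritical set is exactly $P_1$, and every point of $P_1$ is critical. Moreover,
$$\|f\|\le\frac{C_1m}{L_1}\cdot\frac{C_2}{2mE}<1.$$

We now apply Thurston's theorem [DH]. A postcritically finite branched cover with at least five postcritical points is equivalent to a rational map if, on every stable multicurve, the linear map
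$$\gamma\longmapsto\sum_{\gamma'\subset f^{-1}(\gamma)}\frac{\gamma'}{\deg(\gamma'\to\gamma)}$$
has spectral radius less than one. Inessential and peripheral components are omitted from the sum.

Here $|P_1|\ge5$. Evaluate the positive linear functional $\gamma\mapsto\ell(\gamma)^2$ on a nonnegative leading eigenvector. This shows that the spectral radius is at most $\|f\|<1$.

Thus **$f$ is equivalent to a rational map**. That map is hyperbolic, since every postcritical cycle contains a critical point. An equivalence identifies the pullback relations, so we continue to work with $f$.

**Lemma 7.** *If command number $s$ sends $\gamma$ to $\gamma''$, then for all $z\in\mathbb Z$,*
$$T_{K_1}^{2(Dz+\delta s)}\gamma\xrightarrow{f}T_{K_1}^{2z}\gamma''.$$

*Proof.* Put $k=E(B_2z+4s)$. Then $2(Dz+\delta s)=L_1(B_1k+4s)$ and $2mk=L_2(B_2z+4s)$. Apply Lemma 5(a) twice. ∎

Put $\Gamma(z)=T_{K_1}^{2z}\gamma_0$. Inserting the loops $K_1^{\pm2z}$ into $\gamma_0$ gives a cyclically reduced edge path, whose length strictly increases with $z\ge0$. So the $\Gamma(z)$ with $z\ge0$ are pairwise distinct curves.

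The *code* of a sequence of commands $s_0,\dots,s_{N-1}$ is $\sum_i\delta s_iD^i$. Suppose that $s_0,\dots,s_{N-2}$ carry $R(0)$ to $R(v)$, and that $s_{N-1}$ is exit. Then Lemma 7 gives
$$\Gamma(\text{code})\xrightarrow{f^N}\Gamma(v_3). \tag{4}$$

## 6. Short programs with large output

**Proposition 8.** *For every large $M$, there is a sequence $\Pi_M$ of exactly $M$ basic commands carrying $R(0)$ to $R(D^{M+3},D^{2M+3},0)$. One fixed algorithm computes $\Pi_M$ from $(h,D,q,M)$ in space $O(M)$, with an absolute implied constant.*

*Proof.* Let $n$ be the largest even integer with $10n\lambda\le M$. For large $M$ we have $M\le11n\lambda$.

**Loading.** By the Chinese remainder theorem, choose $0<\xi<12q^n$ with
$$p^n\xi\equiv-3\pmod{4q^n},\qquad\xi\equiv-1\pmod3.$$
Write $p^n\xi+3=4q^n\xi'$. Then $\xi'\equiv-1\pmod3$. Since $n$ is even, we also have $\xi\equiv-3\pmod8$. Define integers
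$$k_n=-\frac{\xi'+1}3,\qquad k_{i-1}=2q+8qk_i\quad(1\le i\le n).$$
The vector
$$v=\Big(\frac{q^n}2,\ \frac{\xi+3}8,\ \frac{k_0}2\Big)$$
has integer entries of absolute value less than $q^{3n}$. By alternately doubling and adding, we reach $R(v)$ in at most $6n\lambda$ commands.

**One round.** Suppose that $v_1=q^N/2$ with $n\le N\le\rho n$, and that $v_2,v_3$ are as above. We replace $N$ by $N+n/2$, keeping $v_2$ and $v_3$.

Add $v_2$ to $v_1$, and apply third. This is allowed because $3$ divides $4q^N+\xi+3$. Then apply launch. The loop in the first factor is now
$$T_F^{k_0}w[r],\qquad r=\frac{4q^N+\xi}{12}.$$
Apply gain $n-1$ times and then gain′. With $A=p^nq^{N-n}$, the resulting slope is
$$\Big(\frac pq\Big)^nr+k_n=\frac{A+\xi'}3-\frac1{4q^n}-\frac{\xi'+1}3=\frac{A-1}3-\frac1{4q^n}.$$
By (2), the loop is $T_\alpha^{(A-1)/3}T_\beta^{q^n}\alpha$.

When $d$ divides $A$, burn$(d)$ changes the exponent $(A-1)/3$ to $(A/d-1)/3$. Apply burn$(p)$ a total of $n$ times and burn$(q)$ a total of $N-n$ times. The loop becomes $T_\beta^b\alpha$ with $b=q^n(q/16)^N$. We are therefore in a state $R(v)$ with
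$$v_1=\frac{q^{N+n-1}}{h\,16^N}.$$

Since $\lambda\ge16\rho$, we have $16^N\le q^{n/4}$. So, for large $n$, the number $v_1$ is a power of two and is at least $q^{N+n/2}/2$. Reduce it to this value by at most $n/2$ divisions by $q$ and at most $\lambda$ halvings.

For large $n$, the number of commands in the round is at most
$$3+n+N+\tfrac n2+\lambda\le(\rho+2)n.$$

**Finishing.** Perform $\rho$ rounds. This takes at most $n\lambda$ commands and gives
$$v_1=\tfrac12q^{n+\rho n/2}\ge D^{25n\lambda}\ge D^{2M+3}.$$
Replace $v$ by $(v_1,v_1,0)$. Reduce the first two entries simultaneously to $D^{M+3}$ and $D^{2M+3}$, using at most $\rho n+\lambda\le n\lambda$ commands. The total is at most $8n\lambda+1\le M$. Pad with identity commands.

To write this sequence down, we need only the binary digits of the loaded vector and the exponents above. The former have $O(M)$ bits and can be found in space $O(M)$. The latter have $O(\log M)$ bits. ∎

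## 7. Programs that write programs

We now use the classical method of self-reproduction, due to Kleene and von Neumann: a description is used once as a program and once as data.

### Simulating an automaton

A *tape* is a word $x=x_0\cdots x_{M-1}$ in the alphabet $\{1,\dots,Q-1\}$. Put $x_{-1}=x_M=0$ and $\tau_i=(x_{i-1},x_i,x_{i+1})$. Each letter $a$ carries the number $\sigma(a)$ of a basic command. A tape is *valid* if its *command track* $\sigma(x_0),\dots,\sigma(x_{M-1})$ is $\Pi_M$.

By an *automaton* we mean a cellular automaton that may also delete the last cell or append one cell. In a step $x\mapsto x'$, the new length $M'$ satisfies $|M'-M|\le1$. We require that, by a fixed rule, each triple $\tau_i$ determines:

- the change of length $M'-M$;
- whether cell $i$ survives, its new letter, and whether it becomes the last cell;
- for $i=M-1$, the appended letter, if there is one.

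Fix an automaton, and take $t=t_0+Q^3-1$ in §5. Give the triple $(a,b,c)$ the command number $t_0+a+Qb+Q^2c$.

The *program of a tape* consists of its command track, then the commands of $\tau_0,\dots,\tau_{M-1}$, then exit. Its code is
$$z(x)=\delta\Big(\sum_{i<M}\sigma(x_i)D^i+\sum_{i<M}(t_0+x_{i-1}+Qx_i+Q^2x_{i+1})D^{M+i}+t_0D^{2M}\Big).$$
All digits are less than $D$, so distinct tapes have distinct codes.

**Proposition 9.** *The matrices of the reserved commands can be chosen so that, for every step $x\mapsto x'$ with $x$ valid of length $M$,*
$$\Gamma(z(x))\xrightarrow{f^{2M+1}}\Gamma(z(x')).$$

*Proof.* Group the terms of $z(x')$ by cells of $x'$. Cell $j$ contributes
$$\delta\sigma(x_j')D^j+\delta\Big(t_0+Qx_j'+\mathbf 1_{j<M'-1}\,x_j'D+\mathbf 1_{j>0}\,Q^2x_j'D^{-1}\Big)D^{M'+j}.$$
Assign this contribution to the old cell $i=\min(j,M-1)$. Assign the exit term $\delta t_0D^{2M'}$ to the old cell $M-1$. By the requirements on the automaton,
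$$z(x')=\sum_{i<M}\big(U(\tau_i)+V(\tau_i)D^M\big)D^{i-2}, \tag{5}$$
where $U$ and $V$ depend only on the triple. They are integers in $[0,D^6)$, since each involves only the digit positions $0,\dots,5$. Each summand of (5) is an integer.

Let the command of a triple $\tau$ fix $v_1$ and $v_2$, and act on $v_3$ by
$$v_3\longmapsto\frac{v_3}D+\frac{U(\tau)v_1+V(\tau)v_2}{D^6}.$$
This matrix is allowed because $D^6$ divides $q$. Unused command numbers receive the identity matrix.

Now run the program of $x$. The command track produces $v=(D^{M+3},D^{2M+3},0)$. By induction, after the next $k$ commands, $v_3$ equals $D^{M-k}$ times the sum of the first $k$ terms of (5). In particular it is always an integer, and at $k=M$ it equals $z(x')$. Apply (4). ∎

### Proof of Theorem 1

We describe one automaton, independent of $h$, $D$ and $q$. It determines $Q$ and $t$, and hence the map $f$.

The alphabet contains two *frozen* letters for each basic command. A tape of frozen letters never changes. There are $2^M$ valid frozen tapes of each large length $M$, so Proposition 9 proves (1).

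The remaining letters have several tracks. Let $\mathcal T$ be a Turing machine with a binary tape. Choose $M_0$, computably from $\mathcal T$, so large that Proposition 8 applies to all $M\ge M_0$ and the data below fit in $M_0$ cells.

For $M\ge M_0$, let $x(M,\pm)$ be the tape of length $M$ whose command track is $\Pi_M$ and whose data track records $h,D,q,\mathcal T,M_0$ and the sign. Its work tracks are in a fixed initial state. Define successors as follows.

- The successor of $x(M,+)$ is $x(M+1,-)$ if $\mathcal T$ halts on empty input within $M$ steps. Otherwise it is $x(M+1,+)$.
- The successor of $x(M,-)$ is $x(M-1,-)$ if $M>M_0+1$. It is $x(M_0,+)$ if $M=M_0+1$.

By Proposition 8, one fixed Turing machine computes the successor in space $O(M)$. It does not depend on $h,D,q$ or $\mathcal T$, since these are part of its input. After a fixed enlargement of the alphabet, a cellular automaton simulates it within the $M$ cells, without altering the command track. It writes the successor on a spare track, with up to two letters in the last cell, and writes the change of length in every cell.

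The automaton then runs a firing squad synchronization. This is a fixed finite rule that, started from one end of a row of any length, brings all cells into a designated state simultaneously and for the first time [W]. In the next step, every cell replaces its letter by its spare letters.

This is an automaton in our sense. It passes from each $x(M,\pm)$ to its successor through valid tapes only. Put
$$\gamma_{\mathcal T}=\Gamma\big(z(x(M_0,+))\big).$$
This curve is computable from $\mathcal T$.

If $\mathcal T$ halts, the tape eventually returns to $x(M_0,+)$. By Proposition 9, $\gamma_{\mathcal T}$ is periodic.

If $\mathcal T$ does not halt, the tapes grow without bound. So $\gamma_{\mathcal T}$ has infinitely many iterated preimages. Each curve has finitely many preimages, so König's lemma shows that $\gamma_{\mathcal T}$ is wandering. This proves (2).

Finally, a periodic curve has only finitely many iterated preimages. Indeed, if its period is $k$, its sets of preimages under $f^{jk}$ increase with $j$. Each of these sets consists of disjoint curves, and so has at most $|P_1|-3$ elements.

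Hence $\gamma_{\mathcal T}$ is periodic exactly when $\mathcal T$ halts. This proves (3). ∎

### Proof of Corollary 2

Call a tree $T\supset P$ *dual* to a curve $\gamma$ if it crosses a representative of $\gamma$ exactly once. Every curve has a dual tree, and each tree is dual to only finitely many curves.

Let $T$ be dual to $\gamma$, and let $\gamma'$ be a preimage of $\gamma$. The complement of $T$ is a disc without critical values. So each arc of $\gamma'$ between consecutive crossings with $f^{-1}(T)$ can be pushed into $f^{-1}(T)$ on either side of $\gamma'$. Since $f^{-1}(T)$ is connected, its part on each side of $\gamma'$ is connected.

Choose a spanning tree on each side, join the two by one crossing edge, and prune the unmarked leaves. This gives a lift of $T$ dual to $\gamma'$. Repeating the construction along a wandering sequence of curves produces infinitely many isotopy classes of trees. ∎
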